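\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S^{d-1}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fB}{\mathfrak B}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Strong unique continuation in critical Sobolev spaces]{Strong unique continuation for potentials and conductivities in critical Sobolev spaces}
\author{Claude}
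\date{Autonomous unpublished manuscript}

\subjclass[2020]{35B60, 35J10, 42B37}
\keywords{Strong unique continuation, Carleman estimate, conductivity equation}

\begin{abstract}
By a theorem of Jerison and Kenig, the equation $\Delta u=Vu$ in dimension $d\ge3$ has the strong unique continuation property when $V\in L^{d/2}_{loc}$. The space $L^{d/2}$ is the smallest of the scale invariant Sobolev spaces
\[ W^{\frac dp-2,\,p},\qquad \tfrac d2\le p\le d, \]
and weak unique continuation is known for all of them. We prove that strong unique continuation holds for this class of potentials if and only if $p\le (d+4)/2$. The counterexamples come from real scalar conductivities. In particular, the equation $\dv(\gamma\nabla u)=0$ has the strong unique continuation property for all uniformly elliptic $\gamma\in W^{1,d}$ if and only if $d\le4$. The same dimensional threshold is obtained for the Dirac operator with potentials in $L^d$.
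\end{abstract}
\maketitle

\section{Introduction and results}

Let $\Omega\subset\R^d$, $d\ge3$, be a connected open set. A function $u$ \emph{vanishes to infinite order} at $x_\circ\in\Omega$ if $\|u\|_{L^2(B(x_\circ,r))}=O(r^N)$ as $r\to0$ for every $N$. An equation has the \emph{strong unique continuation property} (SUCP) if zero is its only solution in $H^1_{loc}(\Omega)$ which vanishes to infinite order at some point. The \emph{weak} property asks the same for solutions which vanish on a nonempty open set. We begin with the Schr\"odinger equation
\begin{equation}\label{schr}
\Delta u=Vu .
\end{equation}

Jerison and Kenig \cite{JK} proved the SUCP for $V\in L^{d/2}_{loc}$. The exponent $d/2$ is dictated by scaling, and it cannot be lowered. However, $L^{d/2}$ is only the first member of the increasing family of Sobolev spaces $W^{d/p-2,p}$, $d/2\le p\le d$, all of which scale in the same way. The last member is $W^{-1,d}$. Its elements are the distributions $V=V_0+\dv W$ with $V_0,W\in L^d$, and these still map $H^1$ to $H^{-1}$. So \eqref{schr} makes sense throughout the family.

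Such potentials are usually treated as first order terms. For the inequality
\begin{equation}\label{grad}
|\Delta u|\le W|\nabla u|,\qquad W\in L^d_{loc},
\end{equation}
Wolff proved weak unique continuation in every dimension \cite{W92} and the SUCP for $d\le4$ \cite{W90}. He also showed that the SUCP fails for $d\ge5$ \cite{W94}. Koch and Tataru \cite{KT} included first order terms in divergence form. Their work gives weak unique continuation for \eqref{schr} with $V\in W^{-1,d}_{loc}$. It gives the SUCP under a further condition, of $\ell^1$ type, on the $L^d$ norms of $W$ over the dyadic annuli around $x_\circ$. Membership of $V$ in $W^{d/p-2,p}$ only provides $\ell^p$ summability. On the other hand, Wolff's counterexample uses a general first order term, which need not come from a potential.

This leaves the question of \emph{which of the critical spaces $W^{d/p-2,p}$ guarantee strong unique continuation}. The answer involves an exponent which scaling does not predict.

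\begin{thm}\label{main}
Let $d\ge3$ and $d/2\le p\le d$. The equation \eqref{schr} has the SUCP for every $V\in W^{\frac dp-2,p}_{loc}(\Omega)$ if and only if
\begin{equation}\label{range}
p\le\frac{d+4}2 .
\end{equation}
\end{thm}

The sufficiency holds for complex $V$, and the counterexamples are real. Thus in the Jerison--Kenig theorem one can replace $L^{d/2}$ by $W^{-1,d}$ when $d=3,4$, and by $W^{-\frac8{d+4},\frac{d+4}2}$ when $d\ge5$.

The condition \eqref{range} has the following meaning. A spherical harmonic of degree $k$ can concentrate within distance $k^{-1/2}$ of a great circle. We shall see that a potential supported in the corresponding tube can raise the order of vanishing from $k$ to $k+1$, while the $p$-th power of its norm is $O(k^{\frac{d+2}2-p})$. The sum of these quantities over $k$ diverges exactly when \eqref{range} holds.

\subsubsection*{Conductivity equation}
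Next we consider
\begin{equation}\label{cond}
\dv(\gamma\nabla u)=0,
\end{equation}
where $\gamma$ is a \emph{conductivity}, that is, a real scalar function bounded above and below by positive constants. The SUCP is classical for Lipschitz $\gamma$, even in the anisotropic case \cite{AKS}. The scale invariant substitute for the Lipschitz class is $W^{1,d}$, which also plays a central role in the Calder\'on problem (see \cite{H}). For $\gamma\in W^{1,d}$ the equation \eqref{cond} is the special case of \eqref{grad} in which the drift is the gradient of a real function. Hence it has the weak property for all $d$ and the strong one for $d\le4$. To our knowledge, it has remained open whether the gradient structure restores the SUCP for $d\ge5$. We show that it does not. Let $\mathbb B$ denote the unit ball.

\begin{thm}\label{counter}
Let $d\ge3$, $\frac{d+4}2<p<\infty$, and $\delta>0$. There are a real function $g\in C_c(\mathbb B)\cap C^\infty(\mathbb B\setminus\{0\})$ with
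\[ \|g\|_{L^\infty}+\|g\|_{W^{d/p,p}}<\delta \]
and a nonzero real solution $u\in H^1(\mathbb B)$ of $\dv(e^{2g}\nabla u)=0$ which vanishes to infinite order at the origin.
\end{thm}

\begin{cor}\label{cor-cond}
Let $d\ge3$. The equation \eqref{cond} has the SUCP for every conductivity $\gamma\in W^{1,d}_{loc}$ if and only if $d\le4$. If $d\ge4$ and $d/2\le p<\infty$, it has the SUCP for every conductivity with $\log\gamma\in W^{d/p,p}_{loc}$ if and only if \eqref{range} holds.
\end{cor}

For $d=3$ our results do not decide the range $3<p\le7/2$, where the conductivity has less than one derivative.

\subsubsection*{Dirac operator}
Let $\mathcal D=-i\sum_{j=1}^d\alpha_j\partial_j$, where the $\alpha_j$ are Hermitian matrices with $\alpha_j\alpha_l+\alpha_l\alpha_j=2\delta_{jl}$, and consider
\begin{equation}\label{dirac}
|\mathcal Du|\le W|u| .
\end{equation}
Jerison \cite{J} proved unique continuation for $W\in L^{(3d-2)/2}_{loc}$ (see also \cite{Kim}), whereas the scale invariant class is $L^d$. Our arguments determine when the SUCP holds in this class.

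\begin{cor}\label{cor-dirac}
Let $d\ge3$. The inequality \eqref{dirac} has the SUCP for every $W\in L^d_{loc}$ if and only if $d\le4$.
\end{cor}

The negative half of Corollary \ref{cor-dirac} can also be deduced from \cite{W94}. In all of these statements the SUCP is asserted for every $\Omega$, and the counterexamples are given on $\Omega=\mathbb B$.

\subsubsection*{About the proofs}
The positive results rest on a Carleman estimate whose convex weight is adapted to the potential, a device due to Wolff \cite{W90} and Koch--Tataru \cite{KT}. We select the weight by a stopping time argument, on intervals of variable length. On each interval we work in a space of the type introduced by Haberman and Tataru \cite{HT}. The symbol of the conjugated operator is small only near a set of codimension two. As in the Euclidean estimates of Haberman \cite{H} and Jeong--Kwon--Lee \cite{JKL}, we decompose dyadically around this set and apply a restriction type estimate in one dimension less. The resulting bound has no logarithmic loss, which is what allows equality in \eqref{range}.

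The use of harmonics concentrated near a great circle in a counterexample goes back to Wolff \cite{W94}. For \eqref{grad} one may prescribe $u$ and read off the coefficient, but this is not possible for \eqref{cond}. We prescribe the conductivity instead. A cyclic symmetry reduces the passage from order $k$ to order $k+1$ to a single complex equation, and we solve it by a control argument in $SU(1,1)$.

Section \ref{prelim} contains the bilinear estimate on which the positive results depend. In Section \ref{positive} we prove the Carleman estimate and the sufficiency part of Theorem \ref{main}. Section \ref{negative} is devoted to Theorem \ref{counter}. The remaining assertions are deduced in Section \ref{appl}.

\subsubsection*{Notations}
We write $A\lesssim B$ if $A\le CB$ with a constant independent of the parameters under consideration, and $A\sim B$ if $A\lesssim B\lesssim A$. The space $W^{s,p}$ is $(1-\Delta)^{-s/2}L^p(\R^d)$, and $\dot H^1$ is the completion of $C_c^\infty(\R^d)$ in the norm $\|\nabla u\|_2$.

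We use the coordinates $x=e^{-t}\omega$, where $(t,\omega)\in\cC:=\R\times\Sp$. Set
\[ \La=\Big(-\Delta_{\Sp}+\tfrac{(d-2)^2}4\Big)^{1/2},\qquad P=\partial_t^2-\La^2 . \]
On spherical harmonics of degree $k$ the operator $\La$ equals $\La_k=k+\frac{d-2}2$. If $u=|x|^{-\frac{d-2}2}v$, then $\Delta u=|x|^{-\frac{d+2}2}Pv$. For functions on $\cC$, the symbol $\nabla$ denotes the full gradient, and $\xi$ is the Fourier variable dual to $t$. In Sections \ref{prelim} and \ref{positive} functions may take values in $\C^N$.

\section{Preliminaries: A bilinear estimate on the cylinder}\label{prelim}

In this section and the next we fix
\begin{equation}\label{exponents}
p=\min\Big(d,\frac{d+4}2\Big),\quad \sigma=2-\frac dp,\quad \beta=1-\frac{d+2}{2p},\quad q=\frac{2d}{d-2}.
\end{equation}
Then $0<\sigma\le1$ and $0<\beta\le1/p$. The last inequality is the form in which \eqref{range} will be used.

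\begin{thm}[Sogge \cite{So}]\label{sogge}
If $Y$ is a spherical harmonic of degree $k$ on $\Sp$, then $\|Y\|_q\lesssim(1+k)^{1/q}\|Y\|_2$.
\end{thm}

Let $1\le\la\le\kappa$. The operator $e^{\kappa t}Pe^{-\kappa t}$ is the multiplier
\[ m_\kappa(\xi,\La)=(i\xi-\kappa)^2-\La^2,\qquad |m_\kappa|\sim(|\xi|+|\La-\kappa|)(|\xi|+\La+\kappa). \]
We denote by $X=X_{\kappa,\la}$ the space $H^1(\cC)$ with the norm
\[ \|w\|_X=\big\|(|m_\kappa|+\kappa\la)^{1/2}w\big\|_{L^2(\cC)} . \]
The norm of the dual space $X^*$ is given by the same formula with the exponent $-1/2$. Clearly
\begin{equation}\label{trivial}
\|\partial_tw\|_2+(\kappa\la)^{1/2}\|w\|_2\lesssim\|w\|_X .
\end{equation}
For nonnegative functions $\cV,\cW$ on $\cC$ we set
\[ \fB(w,\psi)=\int_{\cC}\cV|w||\psi|+\cW\big(|\nabla w||\psi|+|w||\nabla\psi|\big). \]

\begin{lem}\label{bilinear}
We have
\[ \fB(w,\psi)\lesssim\Big((\kappa/\la)^\beta\,\big\|\kappa^{-\sigma}\cV+\kappa^{1-\sigma}\cW\big\|_p+\|\cW\|_d\Big)\|w\|_X\|\psi\|_X . \]
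\end{lem}

\begin{proof}
Let $\|w\|_X=1$, $r=2p/(p-1)$, and $A=\kappa^{-\sigma/2}(\kappa/\la)^{\beta/2}$. H\"older's inequality gives
\begin{equation}\label{holder}
\|f\|_r\le\|f\|_2^{\sigma/2}\|f\|_q^{d/(2p)} .
\end{equation}
Write $w=w^\flat+w^\sharp$, where $w^\flat$ is the spectral projection of $w$ to the region $|\xi|+\La\le4\kappa$. Then $\|\nabla w^\sharp\|_2+\kappa\|w^\sharp\|_2\lesssim1$. By Sobolev's inequality and \eqref{holder}, $\|w^\sharp\|_q\lesssim1$ and $\|w^\sharp\|_r\lesssim\kappa^{-\sigma/2}\le A$.

Decompose $w^\flat=\sum_\mu w_\mu$ over $\mu=\la,2\la,4\la,\dots$ with $\mu\lesssim\kappa$. Here $w_\la$ corresponds to $|\xi|+|\La-\kappa|\le\la$, and the other pieces to $\mu/2<|\xi|+|\La-\kappa|\le\mu$. We have $\|w_\mu\|_2\lesssim(\kappa\mu)^{-1/2}$. The function $w_\mu$ involves $O(\mu)$ degrees, each of size $O(\kappa)$. Thus Theorem \ref{sogge}, the Cauchy--Schwarz inequality, and Bernstein's inequality in $t$ yield
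\[ \|w_\mu\|_q\lesssim\kappa^{\frac1q}\mu^{\frac12}\|w_\mu\|_{L^q_tL^2_\omega}\lesssim\kappa^{\frac12-\frac1d}\mu^{\frac12+\frac1d}\|w_\mu\|_2\lesssim(\mu/\kappa)^{1/d}. \]
By \eqref{holder}, $\|w_\mu\|_r\lesssim\kappa^{-\sigma/2}(\kappa/\mu)^{\beta/2}$. Since $\beta>0$, both bounds sum geometrically, and
\begin{equation}\label{embed}
\|w\|_q\lesssim\|w\|_X,\qquad\|w\|_r\lesssim A\|w\|_X .
\end{equation}

The vector fields $\partial_t$ and $\omega_i\partial_j-\omega_j\partial_i$ control the gradient on $\cC$. They commute with our multipliers, and have norm $O(\kappa)$ on the region $|\xi|+\La\le4\kappa$. So \eqref{embed} also gives $\|\nabla w^\flat\|_r\lesssim\kappa A$. Consequently,
\begin{align*}
\int\cV|w||\psi|+\cW|\nabla w||\psi|&\le\big(\|\cV\|_p\|w\|_r+\|\cW\|_p\|\nabla w^\flat\|_r\big)\|\psi\|_r+\|\cW\|_d\|\nabla w^\sharp\|_2\|\psi\|_q\\
&\lesssim\big(A^2\|\cV+\kappa\cW\|_p+\|\cW\|_d\big)\|\psi\|_X .
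\end{align*}
The remaining term is symmetric to the second one.
\end{proof}

To apply this to a distribution $V$, we split $V$ at the frequency $\tau/|x|$.

\begin{lem}\label{split}
Let $V\in W^{-\sigma,p}$ and $\tau\ge1$. Then $V=V^\flat+\dv W$ in $\mathbb B\setminus\{0\}$, where
\[ \big\|(|x|/\tau)^\sigma V^\flat\big\|_{L^p(\mathbb B)}+\big\|(|x|/\tau)^{\sigma-1}W\big\|_{L^p(\mathbb B)}+\|W\|_{L^d(\mathbb B)}\lesssim\|V\|_{W^{-\sigma,p}} . \]
\end{lem}

\begin{proof}
If $\sigma=1$, then $p=d$ and this is the usual representation of $W^{-1,d}$. Let $\sigma<1$ and $\|V\|_{W^{-\sigma,p}}=1$. Let $V=\sum_{k\ge0}V_k$ be the inhomogeneous Littlewood--Paley decomposition. Put $W_0=0$ and $W_k=\nabla\Delta^{-1}V_k$ for $k\ge1$. Since $p\ge2$, the function
\[ G=\Big(\sum_k2^{-k\sigma p}\big(|V_k|+2^k|W_k|\big)^p\Big)^{1/p} \]
satisfies $\|G\|_p\lesssim1$. Take $\phi\in C_c^\infty(2\mathbb B)$ with $\phi=1$ on $\mathbb B$, and set $\phi_k(x)=\phi(2^kx/\tau)$. Since $\phi_0=1$ on $\mathbb B$, the desired identity holds with
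\[ V^\flat=\sum_k(\phi_kV_k+\nabla\phi_k\cdot W_k),\qquad W=\sum_k(1-\phi_k)W_k . \]
At a point $x$ the first sum involves only $2^k\le2\tau/|x|$, and the second only $2^k\ge\tau/|x|$. As $0<\sigma<1$, we get $|V^\flat|\lesssim(\tau/|x|)^\sigma G$ and $|W|\lesssim(\tau/|x|)^{\sigma-1}G$. Finally, Bernstein's inequality gives $\|W_k\|_\infty\lesssim2^{k(d/p+\sigma-1)}=2^k$. Hence
\[ |W|\lesssim\sum_k\min\big(2^k,2^{k(\sigma-1)}G\big)\lesssim G^{1/(2-\sigma)}=G^{p/d}, \]
which gives the bound in $L^d$.
\end{proof}

\section{Carleman estimate: Proof of the sufficiency part of Theorem \ref{main}}\label{positive}

\begin{prop}\label{carleman}
There is $\eps=\eps(d)\in(0,1)$ with the following property. Let $\tau=\La_k+\frac12$ for some $k\ge1$, and suppose that
\begin{equation}\label{small}
\big\|\tau^{-\sigma}\cV+\tau^{1-\sigma}\cW\big\|_p^p\le\eps^2,\qquad\|\cW\|_d\le\eps .
\end{equation}
Then there is a convex function $h(t)$ with $h(0)=0$ and $\tau\le h'\le2\tau$ such that
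\begin{equation}\label{carl}
\tau\|e^hv\|_2\le C(d)\|e^hF\|_2
\end{equation}
whenever $v\in H^1(\cC)$ and $0\le F\in L^2(\cC)$ have compact support and
\begin{equation}\label{ineq}
|\langle Pv,\psi\rangle|\le\fB(v,\psi)+\int F|\psi|\qquad\text{for all }\psi\in H^1(\cC).
\end{equation}
\end{prop}

We first construct the weight. For an interval $J$ let
\[ \nu(J)=\int_{J\times\Sp}\big(\tau^{-\sigma}\cV+\tau^{1-\sigma}\cW\big)^p . \]
Starting from $0$ and moving in both directions, divide $\R$ into consecutive intervals $J$ such that
\[ |J|\le1,\qquad\tau|J|\,\nu(J)\le\eps, \]
with equality in at least one of the two. Let $\mathcal J$ be the family of those with $|J|<1$. By \eqref{small},
\begin{equation}\label{budget}
\sum_{J\in\mathcal J}|J|^{-1}=\frac\tau\eps\sum_{J\in\mathcal J}\nu(J)\le\eps\tau .
\end{equation}
In particular $\mathcal J$ is finite, and every interval has length at least $1/\tau$. Define
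\[ \ell(t)=\min\Big(1,\ \min_{J\in\mathcal J}\big(|J|+\dist(t,J)\big)\Big),\qquad\la(t)=1/\ell(t). \]
The function $\ell$ has Lipschitz constant at most $1$, and $1\le\la\le\tau$.

Let $I(t)$ be the open interval of length $\ell(t)$ centered at $t$. On $I(t)$ we have $\ell(t)/2\le\ell\le3\ell(t)/2$. So each interval of our partition which meets $I(t)$ has length at least $\ell(t)/2$, and there are at most four of them. Therefore
\begin{equation}\label{localsmall}
\frac\tau{\la(t)}\,\nu(I(t))\le8\eps .
\end{equation}

Let $O$ be the set of points at distance less than $1$ from some $J\in\mathcal J$. Outside $O$ we have $\la=1$, and we set $h''=0$ there. Each component of $O$ has length at least $2$. On it we set $h''=c\la^2$, where the constant $c\in[1,2]$ is chosen so that the integral of $h''$ over the component is an integer. Finally, let $h(0)=0$ and $h'=\tau$ near $-\infty$. By \eqref{budget},
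\[ \int h''\le2\sum_{J\in\mathcal J}\Big(3+\int\frac{dt}{(|J|+\dist(t,J))^2}\Big)\le12\eps\tau . \]
Thus $\tau\le h'\le2\tau$ if $\eps\le1/12$. Outside $O$ we have $h'\in\tau+\Z$, so $h'$ is at distance at least $1/2$ from the spectrum of $\La$. Hence, for all $k\ge0$,
\begin{equation}\label{convex}
0\le h''\le2\la^2,\qquad h''+(h'-\La_k)^2\ge\la^2/4 .
\end{equation}

Since $\ell$ is Lipschitz, the usual Whitney construction gives intervals $I_j=I(t_j)$, each of which meets boundedly many others, and functions $\chi_j,\widetilde\chi_j\in C_c^\infty(I_j)$ such that $\sum\chi_j=1$ and $\widetilde\chi_j=1$ near $\supp\chi_j$. Their derivatives of order $m\le2$ are $O(\la_j^m)$, where $\la_j=\la(t_j)$. Put
\[ \kappa_j=h'(t_j),\qquad X_j=X_{\kappa_j,\la_j},\qquad P_h=e^hPe^{-h}=(\partial_t-h')^2-\La^2 . \]
On $I_j$ we have $|h'-\kappa_j|\lesssim\la_j$. It follows that the norms of $X_i$ and $X_j$ are comparable when $I_i\cap I_j\ne\emptyset$. All implicit constants here and in the next two proofs depend only on $d$.

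\begin{lem}\label{glue}
For compactly supported $w\in H^1(\cC)$,
\[ \sum_j\la_j\|\chi_jw\|_{X_j}^2\lesssim\sum_j\la_j\|\chi_jP_hw\|_{X_j^*}^2 . \]
\end{lem}

\begin{proof}
Write $Mw=\la(|\partial_tw|+\tau|w|)$. We first claim that
\begin{equation}\label{L2}
\|Mw\|_2\lesssim\|P_hw\|_2
\end{equation}
if, in addition, $P_hw\in L^2$. Expanding in spherical harmonics, we may assume that $w=w(t)\in H^2(\R)$ and $\La=\La_k$. Let $w_1=(\partial_t-h'+\La_k)w$, so that $P_hw=(\partial_t-h'-\La_k)w_1$. Integration by parts gives
\begin{align*}
\|P_hw\|_2^2&=\|w_1'\|_2^2+\int\big((h'+\La_k)^2+h''\big)|w_1|^2\ge\tau^2\|w_1\|_2^2,\\
\|w_1\|_2^2&=\|w'\|_2^2+\int\big((h'-\La_k)^2+h''\big)|w|^2 .
\end{align*}
So \eqref{L2} follows from \eqref{convex} and $\la\le\tau$.

Now let $w$ be as in the lemma, $f_j=\chi_jP_hw$, and $S=\sum\la_j\|f_j\|_{X_j^*}^2$. Let $L_j=(\partial_t-\kappa_j)^2-\La^2$. For $\chi=\chi_j$ or $\widetilde\chi_j$ we have the pointwise bound
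\begin{equation}\label{freeze}
|(P_h\chi-\chi L_j)z|+|(L_j\chi-\chi P_h)z|\lesssim\mathbf 1_{I_j}Mz .
\end{equation}
Define $z_j$ by applying to $f_j$ the multiplier which equals $1/m_{\kappa_j}$ where $|m_{\kappa_j}|\ge\tau\la_j$ and vanishes elsewhere. By Plancherel's theorem and \eqref{trivial},
\[ \|L_jz_j-f_j\|_2+\|\mathbf 1_{I_j}Mz_j\|_2\lesssim(\tau\la_j)^{1/2}\|f_j\|_{X_j^*} . \]
The sum $z=\sum\widetilde\chi_jz_j$ is finite, and
\[ P_h(z-w)=\sum_j(P_h\widetilde\chi_j-\widetilde\chi_jL_j)z_j+\sum_j\widetilde\chi_j(L_jz_j-f_j). \]
By \eqref{freeze} and bounded overlap, $\|P_h(z-w)\|_2^2+\|Mz\|_2^2\lesssim\tau S$. Applying \eqref{L2} to $z-w$, we obtain
\begin{equation}\label{Mw}
\|Mw\|_2^2\lesssim\tau S .
\end{equation}
Finally, $a+b\lesssim a^2/(a+b)+b$ for $a\ge0$ and $b>0$. Together with \eqref{freeze} this gives
\[ \|\chi_jw\|_{X_j}^2\lesssim\|L_j\chi_jw\|_{X_j^*}^2+\tau\la_j\|\chi_jw\|_2^2\lesssim\|f_j\|_{X_j^*}^2+(\tau\la_j)^{-1}\|\mathbf 1_{I_j}Mw\|_2^2 . \]
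We multiply by $\la_j$, sum over $j$, and use \eqref{Mw}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{carleman}]
Let $w=e^hv$. We use \eqref{ineq} with the test function $e^h\chi_j\psi$. Since $h'+|\chi_j'|\lesssim\tau$,
\[ |\langle\chi_jP_hw,\psi\rangle|\lesssim\int_{I_j\times\Sp}(\cV+\tau\cW)|w||\psi|+\cW\big(|\nabla w||\psi|+|w||\nabla\psi|\big)+e^hF|\psi| . \]
On $I_j$ the function $w$ is the sum of those $\chi_iw$ for which $I_i$ meets $I_j$. Moreover, $\beta\le1/p$ and \eqref{localsmall} imply
\[ (\tau/\la_j)^\beta\nu(I_j)^{1/p}\le\big(\tau\nu(I_j)/\la_j\big)^{1/p}\lesssim\eps^{1/p}. \]
Therefore Lemma \ref{bilinear} and \eqref{trivial} give
\[ \|\chi_jP_hw\|_{X_j^*}\lesssim\eps^{1/p}\sum_{i:\,I_i\cap I_j\ne\emptyset}\|\chi_iw\|_{X_i}+(\tau\la_j)^{-1/2}\|\mathbf 1_{I_j}e^hF\|_2 . \]
We insert this in Lemma \ref{glue}. If $\eps$ is small, the first term is absorbed, and
\[ \tau\|w\|_2^2\lesssim\sum_j\la_j\|\chi_jw\|_{X_j}^2\lesssim\tau^{-1}\|e^hF\|_2^2 . \qedhere \]
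\end{proof}

\begin{proof}[Proof of the sufficiency part of Theorem \ref{main}]
By Sobolev embedding it is enough to treat the exponent $p$ in \eqref{exponents}. We show that for each compact $K\subset\Omega$ there is $\rho>0$ with this property: if a solution $u$ vanishes to infinite order at $x_\circ\in K$, then $u=0$ in $B(x_\circ,e^{-2}\rho)$. The set of points where $u$ vanishes to infinite order is then open and closed in $\Omega$, and the theorem follows.

Near $K$ the potential is the sum of a bounded function and a distribution of arbitrarily small norm in $W^{-\sigma,p}$. Translate $x_\circ$ to the origin. We apply Lemma \ref{split} to the small part and add the bounded part to $V^\flat$. On $B(0,\rho)$ the latter contributes $O(\rho^2)$ to the first norm in that lemma. So the three norms, taken over $B(0,\rho)$, are as small as we wish, uniformly in $\tau\ge1$ and $x_\circ\in K$. They are invariant under the scaling $V^\flat\to\rho^2V^\flat(\rho\,\cdot)$, $W\to\rho W(\rho\,\cdot)$, so we may take $\rho=1$. For $\varphi\in H^1$ with compact support in $\mathbb B\setminus\{0\}$, the equation gives
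\begin{equation}\label{form}
|\langle\Delta u,\varphi\rangle|\le\int|V^\flat||u||\varphi|+|W|\big(|\nabla u||\varphi|+|u||\nabla\varphi|\big)\,dx .
\end{equation}

Let $v=|x|^{\frac{d-2}2}u$. For $t>0$ set $\cV=|x|^2|V^\flat|+(d-2)|x||W|$ and $\cW=|x||W|$, and extend both by zero. Since $dt\,d\omega=|x|^{-d}dx$, the condition \eqref{small} holds. Also, \eqref{form} implies $|\langle Pv,\psi\rangle|\le\fB(v,\psi)$ for $\psi$ compactly supported in $\{t>0\}$.

Let $\eta(t)$ be a cutoff with $0\le\eta\le1$ which is supported in $(0,T+1)$ and equals $1$ on $[1,T]$, with derivatives bounded independently of $T$. Then $\eta v$ satisfies \eqref{ineq} with
\[ F=2|\eta'||\partial_tv|+|\eta''||v|+2\cW|\eta'||v| . \]
By H\"older's and Sobolev's inequalities and \eqref{carl},
\[ \|e^{\tau t}v\|_{L^2(1<t<T)}\lesssim e^{2\tau}\|v\|_{H^1(0<t<1)}+e^{2\tau(T+1)}\|v\|_{H^1(T<t<T+1)} . \]
Since $V\in W^{-1,d}_{loc}$, Caccioppoli's inequality holds on small balls, so $\nabla u$ also vanishes to infinite order at $0$. Thus the last term tends to $0$ as $T\to\infty$. Letting then $\tau\to\infty$, we conclude that $v=0$ for $t>2$.
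\end{proof}

\section{Raising the order of vanishing: Proof of Theorem \ref{counter}}\label{negative}

Throughout this section $z=x_1+ix_2$. The first lemma provides a conductivity which converts the harmonic function $z^k$ into a multiple of $\bar z^{k+1}$.

\begin{lem}\label{block}
For all large $k$ there is a real function $g_k\in C_c^\infty(\{1/2<|x|<1\})$ with
\begin{equation}\label{size}
\|\nabla^mg_k\|_\infty\lesssim k^{m-1}\quad(m=0,1,2),\qquad|\supp g_k|\lesssim k^{-\frac{d-2}2},
\end{equation}
and with the following property. The solution $U$ of $\dv(e^{2g_k}\nabla U)=0$ in $\R^d$ with $U-z^k\in\dot H^1$ satisfies, for some $c_k\ne0$,
\[ U(x)=c_k\bar z^{k+1}+O(|x|^{k+2})\qquad\text{as }x\to0 . \]
\end{lem}

\begin{proof}
\emph{Step 1: a model system.} For $\zeta\in\C$ let
\[ B(\zeta)=\exp\begin{pmatrix}0&\zeta\\ \bar\zeta&0\end{pmatrix}. \]
The matrices in the exponent generate the Lie algebra of the connected group $SU(1,1)$, so the matrices $B(\zeta)$ generate this group. Hence there are $\zeta_1,\dots,\zeta_N$ such that
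\[ B(\zeta_N)\cdots B(\zeta_1)=\begin{pmatrix}-2&\sqrt3\\ \sqrt3&-2\end{pmatrix}. \]
Let $\zeta_{N+1}=\zeta$ be a parameter in a small disc $|\zeta|\le\delta_0$. Choose real functions $\phi_1,\dots,\phi_{N+1}\in C_c^\infty(0,1)$ of integral one, whose supports are disjoint and ordered from left to right. Let $\chi\in C_c^\infty(\R^{d-2})$ be even with $0\le\chi\le1$, and let $0<\ell<\log2$. Set
\[ b(t,\eta)=\ell^{-1}\chi(\eta)\sum_{j=1}^{N+1}\zeta_j\phi_j(t/\ell),\qquad\eta\in\R^{d-2}, \]
and define $a_\pm(t,\eta)$ by
\begin{equation}\label{ode}
\partial_ta_+=b\,a_-,\qquad\partial_ta_-=\bar b\,a_+,\qquad(a_+,a_-)|_{t=0}=(1,0).
\end{equation}
These functions and their derivatives in $\eta$ are bounded uniformly in $t$, $\ell$, and $\zeta$. At $t=\ell$ the pair $(a_+,a_-)$ does not depend on $\ell$, and it is bounded independently of $\chi$. It equals $(1,0)$ where $\chi=0$, and
\[ (-2+\sqrt3\,\zeta,\ \sqrt3-2\bar\zeta)+O(|\zeta|^2) \]
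where $\chi=1$.

Let $\mathfrak g$ be the probability measure on $\R^{d-2}$ proportional to $e^{-|\eta|^2}d\eta$. We first fix $\delta_0$ small. Then we fix $\chi$ sufficiently close, in measure, to the indicator function of the centered ball of $\mathfrak g$-measure $1/3$. Since $\frac23\cdot1+\frac13\cdot(-2)=0$, we obtain for all $|\zeta|\le\delta_0$
\begin{equation}\label{model}
\Big|\sqrt3\int a_+(\ell,\cdot)\,d\mathfrak g-\zeta\Big|\le\frac{\delta_0}2,\qquad\Big|\int a_-(\ell,\cdot)\,d\mathfrak g\Big|\ge\frac12 .
\end{equation}
Below, all estimates are uniform in $\zeta$, and constants depend on $\ell$ only where indicated.

\emph{Step 2: the conductivity and an integral equation.} Write points of $\Sp$ as $(\varrho e^{i\theta},y)$ with $y\in\R^{d-2}$ and $\varrho^2=1-|y|^2$. Let $E=e^{i(2k+1)\theta}$. From now on $b$ and $a_\pm$ are evaluated at $(t,\sqrt k\,y)$. We define
\[ g=\frac1{2k}\big(bE+\bar b\bar E\big). \]
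For fixed $\ell$ this function satisfies \eqref{size}. The equation $\dv(e^{2g}\nabla U)=0$ is equivalent, away from $0$, to $Pv=Qv$, where $v=|x|^{\frac{d-2}2}e^gU$ and
\[ Q=\big(\partial_t^2-(d-2)\partial_t+\Delta_{\Sp}\big)g+|\partial_tg|^2+|\nabla_{\Sp}g|^2 . \]
We have $\Delta_{\Sp}(bE)=(\Delta_{\Sp}b-(2k+1)^2\varrho^{-2}b)E$. On the support of $b$, $\varrho=1+O(1/k)$ and $\Delta_{\Sp}b=O_\ell(k)$. Therefore
\begin{equation}\label{Q}
-\frac Q{2\La_k}=bE+\bar b\bar E+O_\ell(1/k)\qquad\text{in }L^\infty .
\end{equation}

Let $\mathcal S\subset L^2(\Sp)$ consist of the functions which are even in $y$ and whose Fourier modes $e^{im\theta}$ all satisfy $m\equiv k$ modulo $2k+1$. This space is invariant under functions of $\La$ and under multiplication by $Q(t)$. A spherical harmonic with the mode $m$ has degree at least $|m|$. Hence $\La\ge\La_k$ on $\mathcal S$. Furthermore, the harmonics in $\mathcal S$ of degree $k$ and $k+1$ are the multiples of $z^k$ and of $\bar z^{k+1}$, respectively.

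Let $Y$ be the positive multiple of $z^k=\varrho^ke^{ik\theta}$ with $\|Y\|_{L^2(\Sp)}=1$. We look for $v$ in the form
\begin{equation}\label{LS}
v(t)=e^{-\La_kt}Y-\int_0^\ell e^{-\La|t-s|}(2\La)^{-1}Q(s)v(s)\,ds .
\end{equation}
For $w=e^{\La_kt}v\in C([0,\ell];\mathcal S)$ this reads $w=Y+\mathcal Kw+\mathcal Rw$, where
\begin{align*}
\mathcal Kw(t)&=-\int_0^te^{-(\La-\La_k)(t-s)}(2\La)^{-1}Q(s)w(s)\,ds,\\
\mathcal Rw(t)&=-\int_t^\ell e^{-(\La+\La_k)(s-t)}(2\La)^{-1}Q(s)w(s)\,ds .
\end{align*}
Let $k$ be large in terms of $\ell$. By \eqref{Q}, the kernel of the Volterra operator $\mathcal K$ has norm $O(1/\ell)$. So $\|(1-\mathcal K)^{-1}\|\lesssim1$ by Gronwall's inequality. Also $\|\mathcal R\|=O_\ell(1/k)$. Thus $\|(1-\mathcal K-\mathcal R)^{-1}\|\lesssim1$, and there is a unique solution $w$, which depends continuously on $\zeta$.

The formula \eqref{LS} extends $v$ to a solution of $Pv=Qv$ on $\cC$. For $t\ge\ell$ we have $v(t)=e^{-\La(t-\ell)}v(\ell)$, so the corresponding $U$ is harmonic near the origin. For $t\le0$ the integral term is $e^{\La t}$ applied to a fixed function. So, after multiplication by a constant, $U-z^k\in\dot H^1$. The function $\varrho\bar EY$ is a multiple of $\bar z^{k+1}$. It is therefore enough to find $\zeta$ such that
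\begin{equation}\label{goal}
\langle w(\ell),Y\rangle=0,\qquad\langle w(\ell),\varrho\bar EY\rangle\ne0 .
\end{equation}

\emph{Step 3: comparison with the model.} Let $w^\circ=a_+Y+a_-\bar EY$. We claim that
\begin{equation}\label{approx}
\sup_{0\le t\le\ell}\|w(t)-w^\circ(t)\|_2\lesssim\ell+O_\ell(1/k).
\end{equation}
Indeed, $(bE+\bar b\bar E)w^\circ=F_1+F_2$, where
\[ F_1=ba_-Y+\bar ba_+\bar EY,\qquad F_2=ba_+EY+\bar ba_-\bar E^2Y . \]
By \eqref{ode} and \eqref{Q},
\begin{align*}
w^\circ(t)-Y&=\int_0^tF_1\,ds,\\
\mathcal Kw^\circ(t)&=\int_0^te^{-(\La-\La_k)(t-s)}\La_k\La^{-1}(F_1+F_2)\,ds+O_\ell(1/k).
\end{align*}
The function $F_2$ has only the modes $3k+1$ and $-3k-2$, on which $\La-\La_k\ge2k$. So it contributes $O_\ell(1/k)$.

To treat $F_1$, let $f=f_0(\sqrt k\,y)$ with $f_0$ in a bounded subset of $C_c^\infty(\R^{d-2})$. Then
\[ (\La^2-\La_k^2)(fY)=-\big(\Delta_{\Sp}f+2k\nabla f\cdot\nabla\log\varrho\big)Y . \]
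The factor in parentheses is $O(k)$, because $|\nabla f|\lesssim k^{1/2}$ and $|\nabla\log\varrho|\lesssim k^{-1/2}$ on $\supp f$. Hence $\|(\La-\La_k)(fY)\|_2\lesssim1$. The same computation applies to $f\bar EY=(f/\varrho)(\varrho\bar EY)$, with $k+1$ in place of $k$. It follows that $\|(\La-\La_k)F_1\|_2\lesssim1/\ell$, and so
\[ \big\|\big(e^{-(\La-\La_k)(t-s)}\La_k\La^{-1}-1\big)F_1\big\|_2\lesssim\frac{t-s+1/k}\ell . \]
Integrating in $s$, we see that $(1-\mathcal K-\mathcal R)w^\circ-Y$ has norm $O(\ell)+O_\ell(1/k)$. This proves \eqref{approx}.

The measure $|Y|^2d\omega$ is proportional to $(1-|y|^2)^kd\theta\,dy$. Its image under $y\mapsto\sqrt k\,y$ converges to $\mathfrak g$ in total variation. Since different modes are orthogonal,
\[ \langle w^\circ(\ell),Y\rangle\to\int a_+(\ell,\cdot)\,d\mathfrak g,\qquad\langle w^\circ(\ell),\varrho\bar EY\rangle\to\int a_-(\ell,\cdot)\,d\mathfrak g \]
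as $k\to\infty$. Now fix $\ell$ small, and let $k$ be large. By \eqref{model} and \eqref{approx}, the second condition in \eqref{goal} holds for all $|\zeta|\le\delta_0$. Moreover, the continuous map $\zeta\mapsto\zeta-\sqrt3\langle w(\ell),Y\rangle$ sends this disc into itself. By Brouwer's theorem it has a fixed point, at which the first condition holds too.
\end{proof}

Different blocks have different symmetries. When they are placed one inside another, they produce small terms of low degree, and these have to be removed exactly. The next lemma makes this possible.

Let $\mathcal H$ be the space of real harmonic polynomials of degree at most $k+1$. For a real function $U$ harmonic near $0$, let $TU\in\mathcal H$ be its Taylor polynomial of degree $k+1$. Fix $H=\re(cz^k)$ with $c\ne0$. For real $\phi\in C_c^\infty(\{0<|x|<1/2\})$ let $U_\phi$ be the solution of
\[ \dv\big(e^{2(g_k+\phi)}\nabla U_\phi\big)=0,\qquad U_\phi-H\in\dot H^1 . \]
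Since $g_k$ is real, Lemma \ref{block} gives $TU_0=H':=\re(c'z^{k+1})$ with $c'\ne0$.

\begin{lem}\label{onto}
The derivative of the map $\phi\mapsto TU_\phi$ at $\phi=0$ is onto $\mathcal H$.
\end{lem}

\begin{proof}
Let $\Gamma(x,x')$ be the Green function of $-\dv(e^{2g_k}\nabla\,\cdot)$ on $\R^d$. For $|x|,|x'|<1/2$ it is the sum of a positive multiple of $|x-x'|^{2-d}$ and a smooth function. The derivative of $U_\phi$ in the direction $\phi$ is
\[ \dot U(x')=-2\int\phi(x)\nabla U_0(x)\cdot\nabla_x\Gamma(x,x')\,dx . \]
Every linear functional on $\mathcal H$ has the form $f\mapsto(R(\partial)f)(0)$ with $R\in\mathcal H$. Suppose that such a functional, with $R\ne0$, annihilates all $T\dot U$. Then $G(x)=R(\partial_{x'})\Gamma(x,x')|_{x'=0}$ satisfies
\[ \nabla U_0\cdot\nabla G=0\qquad\text{for }0<|x|<1/2 . \]
Let $R_j$ be the homogeneous part of $R$ of top degree $j$. As $R_j$ is harmonic, $R_j(\partial)|x|^{2-d}$ is a nonzero multiple of $|x|^{2-d-2j}R_j(x)$. Up to a nonzero factor, this is the most singular term of $G$. Comparing leading terms at the origin, we get $\nabla H'\cdot\nabla(|x|^{2-d-2j}R_j)=0$, that is,
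\[ |x|^2\,\nabla H'\cdot\nabla R_j=(d-2+2j)(k+1)\,H'R_j . \]
The irreducible polynomial $|x|^2$ must then divide $H'$ or $R_j$. But it divides no nonzero harmonic polynomial, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
Write $[f]=\|(-\Delta)^{d/(2p)}f\|_p$. This quantity is invariant under dilations. Since $d/p<2$, interpolation and \eqref{size} give
\begin{equation}\label{cost}
[g_k]^p\lesssim k^{(\frac dp-1)p-\frac{d-2}2}=k^{\frac{d+2}2-p},
\end{equation}
which is summable because $p>(d+4)/2$.

Fix a large $k_0$. We construct real functions $G_k\in C_c^\infty(\mathbb B\setminus\{0\})$, $k\ge k_0$, such that the solution of
\[ \dv(e^{2G_k}\nabla u_k)=0\ \text{ in }\mathbb B,\qquad u_k=\re z^{k_0}\ \text{ on }\partial\mathbb B, \]
satisfies $u_k=\re(cz^k)+O(|x|^{k+1})$ with some $c\ne0$ depending on $k$. We start with $G_{k_0}=0$.

Suppose that $G_k$ is given, and let $H=\re(cz^k)$ be the leading term of $u_k$. By Lemma \ref{onto} there is a space $\Phi$ of functions $\phi$, with $\dim\Phi=\dim\mathcal H$, on which $\phi\mapsto TU_\phi$ is a local diffeomorphism at $0$. Let $\eps$ be so small that $G_k=0$ on $B(0,2\eps)$. Let $u_{\eps,\phi}$ solve the same Dirichlet problem with $G_k$ replaced by
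\[ G_{\eps,\phi}=G_k+(g_k+\phi)(\cdot/\eps), \]
and set $U_{\eps,\phi}(x)=\eps^{-k}u_{\eps,\phi}(\eps x)$.

We claim that $U_{\eps,\phi}\to U_\phi$ locally uniformly as $\eps\to0$, uniformly for $\phi$ in bounded subsets of $\Phi$. Indeed, $H_\eps=\eps^{-k}u_k(\eps\,\cdot)$ converges to $H$ in $C^1_{loc}$. The difference $D=U_{\eps,\phi}-H_\eps$ belongs to $H^1_0(B(0,1/\eps))$ and solves
\[ \dv\big(e^{2G_{\eps,\phi}(\eps\,\cdot)}\nabla D\big)=-\dv\big((e^{2(g_k+\phi)}-1)\nabla H_\eps\big). \]
So $D$ is bounded in $\dot H^1$. On any fixed ball the coefficient on the left equals $e^{2(g_k+\phi)}$ for small $\eps$. Hence, along any sequence with $\eps\to0$ and $\phi\to\phi_*$, every weak limit of $D$ solves the equation which determines $U_{\phi_*}-H$ uniquely in $\dot H^1$. The claim follows by interior elliptic estimates.

All these functions are harmonic in a fixed neighborhood of $0$. So the continuous maps $\phi\mapsto TU_{\eps,\phi}$ converge to $\phi\mapsto TU_\phi$ uniformly on bounded sets. By the stability of the Brouwer degree, there are $\phi_\eps\in\Phi$ with $\phi_\eps\to0$ and
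\[ TU_{\eps,\phi_\eps}=TU_0=\re(c'z^{k+1}). \]
We set $G_{k+1}=G_{\eps,\phi_\eps}$ for a small $\eps=\eps_k$. Then $u_{k+1}$ has the required form. We choose $\eps_k\le\eps_{k-1}/2$, where $\eps_{k_0-1}=1$, so small that
\begin{gather}
\|G_{k+1}-G_k\|_\infty\le C/k,\qquad[G_{k+1}]^p\le[G_k]^p+Ck^{\frac{d+2}2-p},\label{c1}\\
\|u_{k+1}-u_k\|_{H^1(\mathbb B)}\le\eps_k^k,\qquad|u_{k+1}(x)|\le|x|^{k-1}\ \text{ for }|x|\le\eps_k,\label{c2}
\end{gather}
with $C$ independent of $k$ and $k_0$.

Let us check that this is possible. The first bound in \eqref{c1} follows from \eqref{size} and $\phi_\eps\to0$. For $f_1,f_2\in L^p$ we have $\|f_1+\eps^{-d/p}f_2(\cdot/\eps)\|_p^p\to\|f_1\|_p^p+\|f_2\|_p^p$. Hence $[G_{\eps,\phi_\eps}]^p\to[G_k]^p+[g_k]^p$, and \eqref{cost} gives the second bound. Since $D$ is bounded in $\dot H^1$, we have $\|u_{\eps,\phi_\eps}-u_k\|_{H^1}\le C_k\eps^{k+\frac{d-2}2}$. Finally, $|U_{\eps,\phi_\eps}(x)|\le C_k|x|^{k+1}$ on $\mathbb B$, so that $|u_{\eps,\phi_\eps}(x)|\le C_k|x|^k$ for $|x|\le\eps$. The constants $C_k$ do not depend on $\eps$, and \eqref{c2} follows.

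The functions $G_{k+1}-G_k$ have disjoint supports, which shrink to the origin. By \eqref{c1}, $G_k$ converges uniformly to a function $g\in C_c(\mathbb B)\cap C^\infty(\mathbb B\setminus\{0\})$ with
\[ \|g\|_\infty\lesssim1/k_0,\qquad[g]^p\lesssim\sum_{k\ge k_0}k^{\frac{d+2}2-p}. \]
This gives the required bound on $g$ if $k_0$ is large. By \eqref{c2}, $u_k$ converges in $H^1(\mathbb B)$ to a solution $u$ of $\dv(e^{2g}\nabla u)=0$. It is nonzero, since its boundary value is $\re z^{k_0}$. For $\eps_{k+1}\le r\le\eps_k$, \eqref{c2} also gives
\[ \|u\|_{L^2(B(0,r))}\le\|u_{k+1}\|_{L^2(B(0,r))}+\sum_{j>k}\eps_j^j\lesssim r^{k-1} \]
with a constant independent of $k$. Thus $u$ vanishes to infinite order at the origin.
\end{proof}

\section{Applications: Necessity in Theorem \ref{main} and proofs of Corollaries \ref{cor-cond}, \ref{cor-dirac}}\label{appl}

We pass between \eqref{schr} and \eqref{cond} by the Liouville transformation. Let $d/2\le p\le d$, and let $g\in W^{d/p,p}_{loc}$ be real and bounded. By Sobolev embedding, $\nabla g\in L^d_{loc}$ and $L^{d/2}\subset W^{d/p-2,p}$. Hence
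\begin{equation}\label{liouville}
V=\Delta g+|\nabla g|^2\in W^{\frac dp-2,p}_{loc}.
\end{equation}
Multiplication by $e^{\pm g}$ preserves $H^1_{loc}$ and infinite order vanishing. A function $u$ solves $\dv(e^{2g}\nabla u)=0$ if and only if $e^gu$ solves \eqref{schr} with this $V$.

\begin{proof}[Proof of the necessity part of Theorem \ref{main}]
If $(d+4)/2<p\le d$, take $g$ and $u$ from Theorem \ref{counter}. Then $e^gu$ is a nonzero solution of \eqref{schr} with the real potential \eqref{liouville}, and it vanishes to infinite order at $0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-cond}]
Let $g=\frac12\log\gamma$. If $d/2\le p\le\min(d,\frac{d+4}2)$, the SUCP follows from \eqref{liouville} and Theorem \ref{main}. If $p>\frac{d+4}2$, it fails by Theorem \ref{counter}. For $d\ge4$ these two cases cover all $p\ge d/2$. For the first assertion take $p=d$. Then \eqref{range} means $d\le4$, and $\gamma\in W^{1,d}_{loc}$ if and only if $g\in W^{1,d}_{loc}$.
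\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-dirac}]
Let $d\le4$, so that $p=d$ and $\sigma=1$ in \eqref{exponents}. Since $\mathcal D^2=-\Delta$, the inequality \eqref{dirac} gives
\[ |\langle\Delta u,\varphi\rangle|=|\langle\mathcal Du,\mathcal D\varphi\rangle|\le\sqrt d\int W|u||\nabla\varphi| . \]
This is \eqref{form} with $V^\flat=0$ and a coefficient whose $L^d$ norm is small on small balls, locally uniformly in the center. It also implies Caccioppoli's inequality. So the argument following \eqref{form} applies without change, and proves the SUCP.

Let $d\ge5$, and take $g$ and $u$ from Theorem \ref{counter} with $p=d$. Then $\Delta u=-2\nabla g\cdot\nabla u$ with $\nabla g\in L^d$, so $u\in W^{2,2}_{loc}$ by elliptic regularity. Let $e$ be a constant unit spinor and $\Psi=\mathcal D(ue)$. Since $u$ is real, $|\Psi|=|\nabla u|$. Therefore
\[ |\mathcal D\Psi|=|\Delta u|\le2|\nabla g||\Psi| . \]
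The function $\Psi\in H^1_{loc}$ is nonzero, and by Caccioppoli's inequality it vanishes to infinite order at $0$.
\end{proof}

\end{document}
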